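\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title[Scattering for NLS outside a 2d obstacle]
{Scattering for NLS outside a 2d obstacle, down to the mass--critical power}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
All finite energy solutions of the defocusing Schr\"odinger equation with power $p\geq3$ outside a smooth star--shaped obstacle in the plane are shown to scatter. This is the full range known without an obstacle, and it includes the mass--critical cubic equation. The result extends to spiral obstacles and to some trapping ones, such as two discs. Outside a star--shaped obstacle we also show that generic solutions scatter if $2<p<3$, and that only the zero solution does if $p\le 2$.
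\end{abstract}

\maketitle

\section{Introduction and main results.}

We consider the defocusing equation
\begin{equation}\label{nls}
\left\{\begin{array}{rcl}
i\partial_t u+\Delta u&=&|u|^{p-1}u,\qquad x\in\Omega=\R^2\setminus\Sigma,\quad p>1,\\
u|_{\partial\Omega}&=&0,\\
u(0)&=&u_0\in H^1_0(\Omega),
\end{array}\right.
\end{equation}
and ask whether its solutions behave like linear ones for large times. Throughout, $\Sigma$ is the closure of a nonempty bounded open set with smooth boundary, and $\Omega$ is connected.

In the whole plane every $H^1$ solution scatters when $p\geq3$. This is due to Nakanishi \cite{N} for $p>3$ (see also \cite{CGT,PV1}) and to Dodson \cite{D} for $p=3$. Scattering fails for $p\le2$ \cite{Ba}. For $2<p<3$ it is known for decaying data \cite{TY,BGTV} and for certain random data \cite{SW}, but not for all data in $H^1$; see the discussion in \cite{FGLV}.

Outside a star--shaped obstacle, Planchon and Vega \cite{PV2} obtained scattering for $p\geq5$ from an interaction Morawetz inequality. They observed that the Strichartz estimates of \cite{BSS} lead to $p>4$, and they left open the rest of the expected range. Abou Shakra \cite{AS} proved scattering for $p>4$ when $(x_1,\epsilon x_2)\cdot n>0$ on $\partial\Sigma$ for some $\epsilon\in(0,1]$. Here and below $n$ is the unit normal pointing out of $\Sigma$. To our knowledge this is the best result so far. We reach $p\geq3$, for a larger class of obstacles.

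Some notation is needed. The conserved mass and energy are
\[
M(u)=\int_\Omega|u|^2,\qquad E(u)=\frac12\int_\Omega|\nabla u|^2+\frac1{p+1}\int_\Omega|u|^{p+1},
\]
and we put $\E=M+E$. Let $\Delta_\Omega$ be the Dirichlet Laplacian. A solution \emph{scatters} if there are $u_\pm\in H^1_0(\Omega)$, necessarily unique, such that
\[
\|u(t)-e^{it\Delta_\Omega}u_\pm\|_{H^1}\to0\qquad\text{as }t\to\pm\infty .
\]

Our proof for $p\ge3$ needs neither Strichartz estimates up to the boundary nor an interaction Morawetz inequality on $\Omega$. Near the obstacle, local smoothing already gives an $L^2_tL^\infty_x$ bound for $H^1_0$ data, which suffices for a cubic term. The main point is that a solution with little mass near the obstacle stays close, in $L^4_{t,x}$, to a solution in the whole plane. Cutting off the obstacle produces a compactly supported source which is bounded, but not small, in $L^2_{t,x}$. In two dimensions a weak source acting for a long time can create a wide wave packet whose $L^4_{t,x}$ norm is of order one. We exclude this by means of the logarithmic singularity of the free resolvent at zero energy (Lemma \ref{source}).

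Here is the main result.

\begin{theorem}\label{main}
Let $p\geq3$, and assume one of the following.
\begin{itemize}
\item[(a)] $\Sigma$ is star--shaped.
\item[(b)] More generally, $\mathbb Ax\cdot n\geq0$ on $\partial\Sigma$ for some real matrix $\mathbb A$ with $\mathbb A+\mathbb A^T$ positive definite.
\item[(c)] $\Sigma$ consists of two disjoint convex bodies with positive curvature and a common axis of symmetry.
\end{itemize}
Then for every $u_0\in H_0^1(\Omega)$ the problem \eqref{nls} has a unique solution $u\in C(\R;H^1_0(\Omega))$, and $u$ scatters. Moreover, if $\E(u_0)\le A$ and $2<q<\infty$,
\begin{equation}\label{bound}
\|u\|_{L^4(\R\times\Omega)}+\|u\|_{L^q(\R;L^\infty(\Omega))}\le C(\Omega,p,q,A).
\end{equation}
\end{theorem}

For $p>3$ the choice $q=p-1$ gives the norm used in \cite{PV2,AS}. Diagonal matrices in (b) give the obstacles of \cite{AS}. The field $\mathbb Ax=x+\omega x^\perp$ allows the obstacles $\{r\le\varrho(\theta-\omega\log r)\}$, with $\varrho$ smooth, positive and $2\pi$--periodic, whose arms may wind around the origin any number of times. Case (c) covers any two disjoint discs, and there a ray is trapped.

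Theorem \ref{main} follows from a statement in which the linear flow enters only through one assumption: there is $\sigma\in(0,1/2]$ such that, for every $\chi\in C_c^\infty(\R^2)$,
\begin{equation}\label{res}
\|\chi(-\Delta_\Omega-\lambda\pm i0)^{-1}\chi\|_{L^2\to L^2}\le C_\chi(1+\lambda)^{-\sigma},\qquad\lambda>0 .
\end{equation}
For bounded $\lambda$ this holds outside any nonempty obstacle, and it holds for all $\lambda$ with $\sigma=1/2$ if $\Sigma$ is non--trapping; see \cite[Section 2]{BGT}. Outside two convex bodies with positive curvature only a logarithm is lost, so any $\sigma<1/2$ will do \cite{B2,V}.

\begin{theorem}\label{general}
Let $p\geq3$ and assume \eqref{res}. Then \eqref{nls} is globally well posed in $H^1_0(\Omega)$. The conclusions of Theorem \ref{main} hold if and only if no nonzero solution has a precompact forward orbit $\{u(t):t\geq0\}$ in $H^1_0(\Omega)$. They hold in particular if there is a field $Z\in C^3(\overline\Omega;\R^2)$, with bounded derivatives of orders one to three, such that $Z\cdot n\geq0$ on $\partial\Sigma$ and
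\begin{equation}\label{field}
DZ+DZ^T\geq0,\qquad \dv Z>0,\qquad \Delta\dv Z\le0\qquad\text{in }\Omega .
\end{equation}
\end{theorem}

\begin{remark}
The reduction to a precompact orbit follows the scheme of Kenig and Merle \cite{KM}, but no profile decomposition is needed here. The closest result is that of Lafontaine and Laurent \cite{LL}, who obtain such a reduction for the critical wave equation in three dimensions and apply it to two convex obstacles. General vector field multipliers go back to \cite{St,MRS}, and the degenerate field used for (c) appears for the Helmholtz equation in \cite{CSGS}.
\end{remark}

Below the cubic power we can locate the threshold for generic data.

\begin{theorem}\label{low}
Let $\Sigma$ be star--shaped. If $2<p<3$, the solution of \eqref{nls} scatters for all $u_0$ in a dense $G_\delta$ subset of $H^1_0(\Omega)$, which contains every $u_0\in H^1_0(\Omega)$ with $|x|u_0\in L^2$. If $1<p\le2$, only the zero solution scatters.
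\end{theorem}

\begin{remark}
For decaying data we adapt the arguments of Tsutsumi and Yajima \cite{TY} and of Burq, Georgiev, Tzvetkov and Visciglia \cite{BGTV}. The last assertion is the classical argument of \cite{Ba}. The passage to generic data relies on the interaction Morawetz inequality of \cite{PV2}.
\end{remark}

The next section contains the proofs of Theorems \ref{general}, \ref{main} and \ref{low}, in this order. What remains open is stated at the end.

\section{Proofs.}

We begin with Theorem \ref{general}. Thus \eqref{res} is assumed, and $p\geq3$ unless stated otherwise. Functions on $\Omega$ are extended by zero. We write $F(u)=|u|^{p-1}u$, $U(t)=e^{it\Delta_\Omega}$, and $U_0(t)$ for the free group on $\R^2$. The space $\HH^s$ has norm $\|(1-\Delta_\Omega)^{s/2}f\|_2$, so that $\HH^1=H^1_0(\Omega)$. Finally
\[
S_I(u)=\|u\|_{L^4(I\times\Omega)} .
\]

We use the free Strichartz estimates, and the Christ--Kiselev lemma \cite{CK}: an integral operator which is bounded from $L^a_s$ to $L^b_t$, with Banach space values and $a<b$, remains bounded when its kernel is restricted to $s<t$. Three more facts about the whole plane are needed. The first is local smoothing,
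\begin{equation}\label{free}
\|\chi U_0(t)f\|_{L^2(\R;H^{s+1/2})}\lesssim\|f\|_{H^s},\qquad\chi\in C_c^\infty(\R^2),\ s\in\R .
\end{equation}
Low frequencies cause no trouble here, since Plancherel's theorem in the variable $|\xi|^2$ gives $\sup_x\|U_0(t)f(x)\|_{L^2_t}\lesssim\|f\|_2$. The second is Shao's estimate \cite[Corollary 6.2]{Sh}: if $f$ is radial and $\hat f$ is supported in a fixed compact subset of $\R^2\setminus\{0\}$, then
\begin{equation}\label{shao}
\|U_0(t)f\|_{L^q(\R\times\R^2)}\lesssim\|f\|_2,\qquad q>10/3 .
\end{equation}
The third is the scattering bound of \cite{N,CGT,PV1} for $p>3$ and of \cite{D} for $p=3$: solutions of $i\partial_tz+\Delta z=F(z)$ in $\R^2$ with $\|z(0)\|_{H^1}\le A$ are global, and
\begin{equation}\label{plane}
\|z\|_{L^4(\R\times\R^2)}+\|z\|_{L^{2(p-1)}(\R\times\R^2)}\le C(A).
\end{equation}

By \cite{B1,CV} there is $R$, with $\Sigma\subset B_R=\{|x|<R\}$, such that \eqref{res} holds with exponent $1/2$ whenever $\chi$ is supported in $\{|x|>R\}$. (For non--trapping obstacles this says nothing new.) Set
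\[
K=\Omega\cap B_{R+4},\qquad D=\{|x|>R+2\},
\]
and fix a smooth $\eta$ with $0\le\eta\le1$, $\eta=0$ on $B_{R+2}$ and $\eta=1$ outside $B_{R+3}$. On a time interval $I$ define
\begin{align*}
\|u\|_{X^0}&=\|u\|_{L^\infty L^2(\Omega)}+\|u\|_{L^4L^4(D)},\\
\|u\|_{X^1}&=\|u\|_{L^\infty H^1_0(\Omega)}+\|u\|_{L^2H^{1+\sigma}(K)}+\|u\|_{L^4W^{1,4}(D)},\\
\|u\|_{V}&=\|u\|_{L^{p-1}L^\infty(K)}+\|u\|_{L^{2(p-1)}(I\times\Omega)},\\
\|G\|_{N^k}&=\|(1-\eta)G\|_{L^1\HH^k}+\|\eta G\|_{L^{4/3}W^{k,4/3}(\R^2)},\qquad k=0,1 .
\end{align*}
Implicit constants never depend on $I$. We have
\begin{equation}\label{emb}
\|u\|_{L^qL^\infty(K)}+\|u\|_{L^m(I\times\Omega)}\lesssim\|u\|_{X^1},\qquad2\le q<\infty,\quad4\le m<\infty .
\end{equation}
Indeed $X^1$ controls $L^qH^{1+2\sigma/q}(K)$ by interpolation, which gives the first term. Hence it controls $L^4L^4(\Omega)$ and $L^4L^\infty(\Omega)$. For $m\geq6$ use $\|u\|_m^m\le\|u\|_\infty^4\|u\|_{m-4}^{m-4}$, and interpolate for $4<m<6$. In particular $\|u\|_V\lesssim\|u\|_{X^1}$, because $p\geq3$. We also record that
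\begin{equation}\label{near}
\|u\|_{L^4(I\times K)}^2\le\|u\|_{L^\infty L^2(K)}\|u\|_{L^2L^\infty(K)}\lesssim\|u\|_{L^\infty L^2(K)}\|u\|_{X^1}.
\end{equation}

The first lemma follows the method of \cite{ST,BGT}.

\begin{lemma}\label{linear}
Let $i\partial_tu+\Delta_\Omega u=G$ on an interval $I\ni t_0$. Then
\[
\|u\|_{X^k}\lesssim\|u(t_0)\|_{\HH^k}+\|G\|_{N^k},\qquad k=0,1 .
\]
For $k=1$ the right side also controls $\|u\|_{L^qL^\infty(\Omega)}$, $2<q<\infty$.
\end{lemma}

\begin{proof}
The spectrum of $\Delta_\Omega$ is absolutely continuous. So \eqref{res}, Stone's formula and Plancherel's theorem give the case $s=0$ of
\begin{equation}\label{smooth}
\|\chi U(t)f\|_{L^2(\R;H^s(\Omega))}\lesssim\|f\|_{\HH^{s-\sigma}},\qquad0\le s\le2 .
\end{equation}
Applying it to $\Delta_\Omega f$ and using local elliptic regularity gives $s=2$, and the other values follow by interpolation. If $\chi$ is supported in $\{|x|>R\}$ we may replace $\sigma$ by $1/2$. We may then also take $-2\le s\le0$, by writing $U(t)f=(1-\Delta)U(t)(1-\Delta_\Omega)^{-1}f$.

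Let $\zeta$ be smooth, with $\zeta=0$ on $B_{R+1}$ and $\zeta=1$ on $D$, and let $k\in\{-1,0,1\}$. The function $\zeta U(t)f$ solves the free equation with the compactly supported source $[\Delta,\zeta]U(t)f$, whose $L^2H^{k-1/2}$ norm is at most $C\|f\|_{\HH^k}$. The dual of \eqref{free}, the free Strichartz estimates and the Christ--Kiselev lemma yield
\begin{equation}\label{far}
\|\zeta U(t)f\|_{L^qW^{k,r}(\R^2)}\lesssim\|f\|_{\HH^k},\qquad\frac1q+\frac1r=\frac12,\quad2<q<\infty .
\end{equation}
Since $W^{1,r}\subset L^\infty$, estimates \eqref{emb}, \eqref{smooth} and \eqref{far} prove the lemma for $G=0$. Minkowski's inequality handles $(1-\eta)G$. Finally $\eta G=\zeta\eta G$, so the dual of \eqref{far} with index $-k$ gives
\[
\Big\|\int U(-s)\eta G(s)\,ds\Big\|_{\HH^k}\lesssim\|\eta G\|_{L^{4/3}W^{k,4/3}} .
\]
All time exponents in the norms to be estimated exceed $4/3$, so the Christ--Kiselev lemma concludes the proof.
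\end{proof}

\begin{lemma}\label{nonlin}
There is $\theta\in(0,1)$ such that
\begin{align}
\|F(u)-F(v)\|_{N^0}&\lesssim(\|u\|_V+\|v\|_V)^{p-1}\|u-v\|_{X^0},\label{diff}\\
\|F(u)\|_{N^1}&\lesssim S_I(u)^\theta\|u\|_{X^1}^{p-\theta}.\label{tame}
\end{align}
\end{lemma}

\begin{proof}
The first bound is H\"older's inequality. Let $m=2(p-1)\geq4$. As $H^\sigma(K)\subset L^{2/(1-\sigma)}(K)$, H\"older's inequality also gives
\[
\|F(u)\|_{N^1}\lesssim\big(\|u\|_{L^mL^{m/\sigma}(K)}+\|u\|_{L^m(I\times\Omega)}\big)^{p-1}\|u\|_{X^1}.
\]
For small $\vartheta>0$ define $q\in(2,\infty)$ by $1/m=\vartheta/4+(1-\vartheta)/q$. Since $4/\vartheta\geq m/\sigma$ and $K$ is bounded,
\[
\|u\|_{L^mL^{m/\sigma}(K)}\lesssim S_I(u)^\vartheta\|u\|_{L^qL^\infty(K)}^{1-\vartheta}.
\]
Interpolate $L^m(I\times\Omega)$ between $L^4$ and $L^{2m}$, and use \eqref{emb}.
\end{proof}

\begin{proposition}\label{cauchy}
For every $p>1$ the problem \eqref{nls} has a global solution in $C(\R;H^1_0)$, unique in $L^\infty_{loc}H^1_0$. Mass and energy are conserved, and the flow is continuous on $\R\times H^1_0$. If $p\geq3$, $\E(u)\le A$ and $S_I(u)\le L$, then
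\[
\|u\|_{X^1(I)}+\|u\|_{L^q(I;L^\infty)}\le C(q,A,L),\qquad2<q<\infty,
\]
and $u$ scatters if $I=\R$. If $p\ge3$ and $\E(u)$ is small enough, then $S_\R(u)\le1$.
\end{proposition}

\begin{proof}
By \cite[Theorems 3.3.9 and 3.4.1]{C}, the first two sentences follow from uniqueness in $L^\infty(J;H^1_0)$ for bounded intervals $J$. For $p\le3$ this holds in any planar domain \cite[Theorem 3.6.1]{C}.

Let $p\geq3$ and let $u\in L^\infty(J;H^1_0)$ be a solution. Then $F(u)\in L^\infty W^{1,r}_0$ for $1<r<2$, hence $F(u)\in L^\infty\HH^{1-\sigma/2}$. Duhamel's formula and \eqref{smooth} give $u\in L^2(J;H^{1+\sigma/2}(K))$. Interpolating as for \eqref{emb}, and using Sobolev's embedding, we find that $u$ has finite $V(J)$ and $X^0(J)$ norms. Uniqueness follows from Lemma \ref{linear} and \eqref{diff} on short intervals. It also follows that $F(u)\in N^1(J)$, so $\|u\|_{X^1(J)}<\infty$.

On every compact $J$, Lemma \ref{linear} and \eqref{tame} now give
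\[
\|u\|_{X^1(J)}\le CA^{1/2}+CS_J(u)^\theta\|u\|_{X^1(J)}^{p-\theta}.
\]
As $S_J(u)\lesssim\|u\|_{X^1(J)}$, a continuity argument proves the assertion on small data. For general $A$ it gives $\|u\|_{X^1(J)}\le2CA^{1/2}$ whenever $S_J(u)\le\epsilon(A)$. Subdividing $I$, we bound $\|u\|_{X^1(I)}$, then $\|F(u)\|_{N^1(I)}$, and then $\|u\|_{L^qL^\infty}$. Scattering follows from
\[
\|U(-t')u(t')-U(-t)u(t)\|_{H^1}\lesssim\|F(u)\|_{N^1([t,t'])} .\qedhere
\]
\end{proof}

\begin{lemma}\label{stab}
Let $0\in I$, and let $u_j$ be solutions with $\E(u_j)$ bounded. Suppose that $\tilde u_j$ is bounded in $X^1(I)$, that $i\partial_t\tilde u_j+\Delta_\Omega\tilde u_j=F(\tilde u_j)+e_j$, and that
\[
\|e_j\|_{N^0(I)}+\|u_j(0)-\tilde u_j(0)\|_2\to0 .
\]
Then $\limsup S_I(u_j)<\infty$.
\end{lemma}

\begin{proof}
Let $L=1+\sup_jS_I(\tilde u_j)$. If the claim fails, then along a subsequence there are compact intervals $J_j\subset I$ containing $0$ with $S_{J_j}(u_j)=L$. By Proposition \ref{cauchy}, $\|u_j\|_{X^1(J_j)}$ is bounded. So $J_j$ splits into a bounded number of intervals on which the $V$ norms of $u_j$ and $\tilde u_j$ are below any prescribed constant. Applying Lemma \ref{linear} and \eqref{diff} on these in turn, we get $\|u_j-\tilde u_j\|_{X^0(J_j)}\to0$. Together with \eqref{near} this gives $S_{J_j}(u_j-\tilde u_j)\to0$, which contradicts the choice of $L$.
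\end{proof}

The next lemma, on the free equation, is the key step.

\begin{lemma}\label{source}
Let $B$ be a ball and $I_j=[0,T_j]$. Let $g_j$ be supported in $I_j\times B$, and put
\[
w_j(t)=\int_0^tU_0(t-s)g_j(s)\,ds .
\]
Assume that both $g_j$ and $w_j$ are bounded in $L^2(I_j\times B)$, and that $g_j\to0$ in $L^\infty H^{-1}(\R^2)$. Then $\|w_j\|_{L^4(I_j\times\R^2)}\to0$.
\end{lemma}

\begin{proof}
We first show that, for any intervals $J_j=[a_j,b_j]\subset I_j$,
\begin{equation}\label{claim}
\|U_0(t)\phi_j\|_{L^4(\R\times\R^2)}\to0,\qquad\text{where }\phi_j=\int_{J_j}U_0(-s)g_j(s)\,ds .
\end{equation}
Set
\[
G_j(\tau,y)=\int_{J_j}e^{is\tau}g_j(s,y)\,ds,\qquad m_j(\tau)=\int_BG_j(\tau,y)\,dy .
\]
Then $G_j$ is bounded in $L^2(\R\times B)$, and
\begin{equation}\label{hat}
\hat\phi_j(\xi)=\int_Be^{-iy\cdot\xi}G_j(|\xi|^2,y)\,dy .
\end{equation}
By the dual of \eqref{free}, $\phi_j$ and $w_j(a_j)$ are bounded in $H^{1/2}$. This will take care of high frequencies.

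For low frequencies consider
\[
\tilde w_j(t)=\int_{J_j\cap\{s<t\}}U_0(t-s)g_j(s)\,ds .
\]
It vanishes for $t<a_j$, equals $w_j(t)-U_0(t-a_j)w_j(a_j)$ on $J_j$, and equals $U_0(t)\phi_j$ for $t>b_j$. By the hypothesis on $w_j$ and \eqref{free}, it is bounded in $L^2(\R\times B)$. For $\im z>0$ we have $\int e^{itz}\tilde w_j\,dt=-i(-\Delta-z)^{-1}G_j(z)$. Letting $\im z\to0$, we see that the Fourier transform in time of $\tilde w_j$ is given, for $\tau>0$ and $x\in B$, by
\[
\frac14\int_BH_0^{(1)}(\sqrt\tau\,|x-y|)\,G_j(\tau,y)\,dy .
\]
The Hankel function satisfies $H_0^{(1)}(r)=\frac{2i}\pi\log r+O(1)$ for bounded $r$. So for $0<\tau<1$ the last expression equals
\[
\frac i{4\pi}\,m_j(\tau)\log\tau+O\big(\|G_j(\tau)\|_{L^2(B)}\big),
\]
uniformly in $x\in B$. Plancherel's theorem gives
\[
\int_0^1|\log\tau|^2|m_j(\tau)|^2\,d\tau\le C .
\]
By \eqref{hat}, $|\hat\phi_j(\xi)|\le|m_j(|\xi|^2)|+C|\xi|\,\|G_j(|\xi|^2)\|_{L^2(B)}$. Hence, for $0<\kappa<1/2$,
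\[
\int_{|\xi|<\kappa}|\hat\phi_j|^2\,d\xi\lesssim\int_0^{\kappa^2}\big(|m_j(\tau)|^2+\tau\|G_j(\tau)\|^2_{L^2(B)}\big)\,d\tau\lesssim|\log\kappa|^{-2}.
\]
Let $\Pi$ be a Fourier multiplier with radial symbol $\psi\in C_c^\infty(\R^2\setminus\{0\})$, where $0\le\psi\le1$ and $\psi=1$ for $\kappa\le|\xi|\le1/\kappa$. We have shown that, uniformly in $j$,
\begin{equation}\label{tails}
\|U_0(t)(1-\Pi)\phi_j\|_{L^4_{t,x}}\lesssim\|(1-\Pi)\phi_j\|_2\lesssim|\log\kappa|^{-1}+\kappa^{1/2}.
\end{equation}

We turn to $\Pi\phi_j$. By \eqref{hat}, $\Pi\phi_j=\int_B\phi_{j,y}(\cdot-y)\,dy$, where $\phi_{j,y}$ has Fourier transform $\psi(\xi)G_j(|\xi|^2,y)$. Each $\phi_{j,y}$ is radial, and $\|\phi_{j,y}\|_2\lesssim\|G_j(\cdot,y)\|_{L^2(\R)}$. So \eqref{shao} and Minkowski's inequality give
\[
\|U_0(t)\Pi\phi_j\|_{L^{7/2}_{t,x}}\le C_\kappa .
\]
The kernel of $U_0(t)\Pi$ and its gradient are bounded by $C_\kappa(1+|t|)^{-1}$. Since $g_j(s)$ is supported in $B$,
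\[
\|U_0(t)\Pi\phi_j\|_{L^\infty_x}\le C_\kappa\int\frac{\|g_j(s)\|_{H^{-1}}}{1+|t-s|}\,ds\le C_\kappa'\|g_j\|_{L^4H^{-1}} .
\]
The right side tends to zero, because $g_j$ is bounded in $L^2H^{-1}$ and tends to zero in $L^\infty H^{-1}$. By interpolation, $U_0(t)\Pi\phi_j\to0$ in $L^4_{t,x}$. Letting $\kappa\to0$ in \eqref{tails} proves \eqref{claim}.

Now fix an integer $k$, and split $I_j$ into $k$ intervals on each of which $\|g_j\|_{L^2_{t,x}}\le Ck^{-1/2}$. On one of them, say $[a,b]$, $w_j$ is the sum of at most $k$ free waves of the type \eqref{claim} and of $\int_a^tU_0(t-s)g_j(s)\,ds$. By the dual of \eqref{free}, the Strichartz estimate and the Christ--Kiselev lemma, the last term has $L^4([a,b]\times\R^2)$ norm at most $Ck^{-1/2}$. Summing fourth powers,
\[
\limsup_{j\to\infty}\|w_j\|^4_{L^4(I_j\times\R^2)}\le Ck\cdot k^{-2},
\]
and $k$ is arbitrary.
\end{proof}

\begin{proposition}\label{decouple}
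For every $A$ there are $\delta>0$ and $L<\infty$ with the following property. If $u$ solves \eqref{nls}, $\E(u)\le A$, and $\|u(t)\|_{L^2(K)}\le\delta$ for all $t$ in an interval $I$, then $S_I(u)\le L$.
\end{proposition}

\begin{proof}
Let $L_0$ bound the left side of \eqref{plane} for all data $\eta f$ with $\E(f)\le A$, and put $L=L_0+1$. If no $\delta$ works, then after shrinking and translating the intervals we find solutions $u_j$ and intervals $I_j=[0,T_j]$ with
\[
\E(u_j)\le A,\qquad S_{I_j}(u_j)=L,\qquad\|u_j\|_{L^\infty(I_j;L^2(K))}\to0 .
\]
By Proposition \ref{cauchy}, $u_j$ is bounded in $X^1(I_j)$. By \eqref{near}, $\|u_j\|_{L^4(I_j\times K)}\to0$.

Let $B=B_{R+4}$, let $g_j=[\Delta,\eta]u_j=2\dv(u_j\nabla\eta)-u_j\Delta\eta$ on $I_j$, and define $w_j$ as in Lemma \ref{source}. Then
\begin{equation}\label{cut}
\eta u_j(t)=U_0(t)\eta u_j(0)-i\int_0^tU_0(t-s)\eta F(u_j)\,ds-iw_j(t).
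\end{equation}
The source $g_j$ is bounded in $L^2(I_j\times B)$ and tends to zero in $L^\infty H^{-1}$. The left side of \eqref{cut} is bounded in $L^2(I_j\times B)$. So are the first two terms on the right, by \eqref{free}, the dual Strichartz estimate and the Christ--Kiselev lemma, since $\eta F(u_j)$ is bounded in $L^{4/3}_{t,x}$. Hence so is $w_j$, and Lemma \ref{source} gives $\|w_j\|_{L^4(I_j\times\R^2)}\to0$. Moreover
\[
\|\eta F(u_j)-F(\eta u_j)\|_{L^{4/3}(I_j\times\R^2)}\le\|u_j\|_{V}^{p-1}\|u_j\|_{L^4(I_j\times K)}\to0 .
\]

Let $z_j$ be the nonlinear solution in $\R^2$ with data $\eta u_j(0)$, and let $d_j=\eta u_j-z_j$. From \eqref{cut} and the Strichartz estimates, uniformly for $t\in I_j$,
\[
\|d_j\|_{L^4([0,t]\times\R^2)}\le o(1)+C\big\|(|u_j|+|z_j|)^{p-1}d_j\big\|_{L^{4/3}([0,t]\times\R^2)} .
\]
Split $I_j$ into a bounded number of consecutive intervals on each of which $C\|(|u_j|+|z_j|)^{p-1}\|_{L^2_{t,x}}\le1/2$. Induction over these intervals gives $\|d_j\|_{L^4(I_j\times\R^2)}\to0$. Therefore $S_{I_j}(u_j)\le L_0+o(1)$, a contradiction.
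\end{proof}

\begin{proposition}\label{critical}
Let $\Lambda(A)=\sup\{S_\R(u):\E(u)\le A\}$, the supremum being over solutions of \eqref{nls}. If $\Lambda(A)=\infty$ for some $A$, then some nonzero solution has a precompact forward orbit in $H^1_0$.
\end{proposition}

\begin{proof}
Let $A_c=\sup\{A:\Lambda(A)<\infty\}$. It is finite by assumption, and positive by Proposition \ref{cauchy}. Take $\delta$ from Proposition \ref{decouple} with $A=A_c+1$. We claim that if solutions $u_j$ satisfy
\begin{equation}\label{ps}
\limsup\E(u_j)\le A_c,\qquad S_\R(u_j)\to\infty,\qquad\|u_j(0)\|_{L^2(K)}\geq\delta,
\end{equation}
then $u_j(0)$ has a convergent subsequence in $H^1_0$. The value $S_\R(u_j)=\infty$ is allowed.

Pass to a subsequence such that $u_j(0)\to\phi$ weakly in $H^1_0$ and almost everywhere. By Rellich's theorem $\phi\neq0$. With $r_j=u_j(0)-\phi$, the Brezis--Lieb lemma gives
\[
\E(u_j)=\E(\phi)+\E(r_j)+o(1).
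\]
If the claim fails then $\liminf\E(r_j)>0$, so $\E(\phi)<A_c$ and $\limsup\E(r_j)<A_c$. For large $j$, the solutions $v$ and $v_j$ with data $\phi$ and $r_j$ are therefore bounded in $X^1(\R)$.

The sequence $v_j$ is bounded in $L^\infty H^1_0\cap W^{1,\infty}H^{-1}$, hence precompact in $C_{loc}(\R;L^r_{loc}(\overline\Omega))$ for all $r<\infty$. Any limit is a solution in $L^\infty H^1_0$ with zero data, and so vanishes. Thus $v_j\to0$ in $L^2_{loc}(\R\times\overline\Omega)$. As $v_j$ is bounded in $L^4_{t,x}$, approximating $v$ in $L^4_{t,x}$ by bounded functions with compact support gives $\|vv_j\|_{L^2(\R\times\Omega)}\to0$.

The error $e_j=F(v)+F(v_j)-F(v+v_j)$ satisfies $|e_j|\lesssim|vv_j|\,h_j$, where $h_j=(|v|+|v_j|)^{p-2}$. Hence
\[
\|e_j\|_{N^0(\R)}\lesssim\|vv_j\|_{L^2_{t,x}}\big(\|h_j\|_{L^2L^\infty(K)}+\|h_j\|_{L^4_{t,x}}\big)\to0,
\]
by \eqref{emb} and $p-2\geq1$. Lemma \ref{stab} with $\tilde u_j=v+v_j$ now contradicts \eqref{ps}. This proves the claim.

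Choose solutions with $\E(u_j)\le A_c+1/j$ and $S_\R(u_j)\geq j$. By Proposition \ref{decouple}, suitable time translates satisfy \eqref{ps} for large $j$. So we may assume that $u_j(0)$ converges to the data of a solution $u$ with $\E(u)\le A_c$ and $\|u(0)\|_{L^2(K)}\geq\delta$. By Lemma \ref{stab}, $S_\R(u)=\infty$. Replacing $u(t)$ by $\bar u(-t)$ if necessary, we have $S_{[a,\infty)}(u)=\infty$ for every $a$.

The closed set
\[
\mathcal T=\{t\geq0:\|u(t)\|_{L^2(K)}\geq\delta\}
\]
contains $0$, and it is unbounded by Proposition \ref{decouple}. The claim, applied to time translates of $u$, shows that $u(\mathcal T)$ is precompact.

Suppose that $[0,\infty)\setminus\mathcal T$ has components $(a_j,b_j)$ with $b_j-a_j\to\infty$. Along a subsequence $u(a_j)$ converges to the data of a solution $\tilde u$. By continuity of the flow, $\|\tilde u(t)\|_{L^2(K)}\le\delta$ for all $t\geq0$. So $\tilde u\in X^1([0,\infty))$, by Propositions \ref{decouple} and \ref{cauchy}. Lemma \ref{stab} then gives $S_{[a_j,\infty)}(u)<\infty$ for large $j$, which is false.

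The components therefore have length at most some $\ell$. The forward orbit of $u$ lies in the image of the compact set $[0,\ell]\times\overline{u(\mathcal T)}$ under the flow, and is thus precompact.
\end{proof}

It remains to exclude precompact orbits. For a real vector field $Y$ put $P_Y(f)=\im\int_\Omega\bar f\,Y\cdot\nabla f$ and
\begin{multline*}
Q_Y(f)=2\re\int_\Omega\sum_{k,l}\partial_kY_l\,\partial_kf\,\partial_l\bar f-\frac12\int_\Omega(\Delta\dv Y)|f|^2\\
+\frac{p-1}{p+1}\int_\Omega(\dv Y)|f|^{p+1}.
\end{multline*}

\begin{lemma}\label{virial}
Let $p>2$, and let $Y\in C^3(\overline\Omega;\R^2)$ have bounded support, with $Y\cdot n\geq0$ on $\partial\Sigma$. Every solution of \eqref{nls} satisfies
\[
P_Y(u(t_2))-P_Y(u(t_1))\geq\int_{t_1}^{t_2}Q_Y(u(t))\,dt,\qquad t_1<t_2 .
\]
\end{lemma}

\begin{proof}
By continuity of the flow we may take $u_0\in H^2\cap H^1_0$. Since $\|F(u)\|_{H^2}\lesssim\|u\|_\infty^{p-1}\|u\|_{H^2}$, the $H^2$ norm of $u$ stays bounded as long as $\int\|u\|_\infty^{p-1}dt$ is finite. This is so on every bounded interval, by Proposition \ref{cauchy} if $p\geq3$ and by the Brezis--Gallouet inequality \cite{BG} if $p<3$. The usual integrations by parts are therefore justified, and they give
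\begin{align*}
\frac d{dt}P_Y(u)&=-\re\int_\Omega\overline{(\Delta u-F(u))}\,(2Y\cdot\nabla u+u\dv Y)\\
&=Q_Y(u)+\int_{\partial\Sigma}(Y\cdot n)|\partial_nu|^2\,dS .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
If no nonzero solution has a precompact forward orbit, Propositions \ref{critical} and \ref{cauchy} give \eqref{bound} and scattering. Conversely, suppose that $u\ne0$ has a forward orbit with compact closure $\mathcal C$. By conservation of mass $0\notin\mathcal C$. So $\|u(t)\|_4$ is bounded below for $t\ge0$, and \eqref{bound} fails.

Assume finally that $Z$ exists, and that $u$ and $\mathcal C$ are as above. The functional $Q_Z$ is continuous on $H^1_0$, and by \eqref{field} it is positive away from zero. So $Q_Z\geq2c>0$ on $\mathcal C$. Let $Y=\chi(x/\rho)Z$, where $\chi\in C_c^\infty(\R^2)$ equals $1$ on the unit ball and $\rho\geq R+1$. Since $|Z|\lesssim1+|x|$, the derivatives of $Y$ of orders one to three are bounded independently of $\rho$. Thus
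\begin{equation}\label{trunc}
|Q_Y(f)-Q_Z(f)|\le C\int_{|x|>\rho}\big(|\nabla f|^2+|f|^2+|f|^{p+1}\big).
\end{equation}
By compactness, $Q_Y\geq c$ on $\mathcal C$ when $\rho$ is large. Lemma \ref{virial} gives $P_Y(u(t))\geq P_Y(u_0)+ct$ for $t>0$. This is impossible, because $P_Y$ is bounded on $\mathcal C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After a translation, (a) is the case $\mathbb A=\mathrm{Id}$ of (b). In case (b) take $Z=\mathbb Ax$. Its divergence is a positive constant, so \eqref{field} holds. Along a generalized ray $(x,\xi)$ of unit speed, $\xi$ changes only at the boundary and in the direction of $n$. So $\mathbb Ax\cdot\xi$ increases at a rate at least $\min_{|\xi|=1}\mathbb A\xi\cdot\xi>0$, as in \cite{St,MRS}. Hence $\Sigma$ is non--trapping and \eqref{res} holds.

In case (c) we have already recalled \eqref{res}. Let the axis of symmetry be $\{x_2=0\}$, and take $Z=(0,x_2)$. Then \eqref{field} holds, and $Z\cdot n=x_2n_2\geq0$ by convexity and symmetry. In both cases Theorem \ref{general} applies.
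\end{proof}

\begin{proof}[Proof of Theorem \ref{low}]
Let $\Sigma$ be star--shaped about the origin. By time reversal and Baire's theorem it is enough to consider $t\to+\infty$. Define isometries $\mathcal U_t:L^2(\Omega)\to L^2(\R^2)$ by
\[
(\mathcal U_tf)(y)=t\,e^{-it|y|^2/4}f(ty).
\]
The wave operators of $\Delta_\Omega$ exist and are complete \cite[Section XI.10]{RS}. Combined with the large time asymptotics of $U_0(t)$, this says that $\mathcal U_tU(t)$ converges strongly to a unitary operator $\mathcal W:L^2(\Omega)\to L^2(\R^2)$, which turns $-\Delta_\Omega$ into multiplication by $|y|^2/4$.

If $u$ solves \eqref{nls}, then $v(t)=\mathcal U_tu(t)$ solves
\begin{equation}\label{lens}
i\partial_tv+t^{-2}\Delta v=t^{1-p}F(v)\qquad\text{in }t^{-1}\Omega .
\end{equation}
These domains increase to $\R^2\setminus\{0\}$. So for $\psi\in C_c^\infty(\R^2\setminus\{0\})$ and $t\geq t_\psi$,
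\begin{equation}\label{test}
i\frac d{dt}\langle v,\psi\rangle=t^{1-p}\langle F(v),\psi\rangle-t^{-2}\langle v,\Delta\psi\rangle .
\end{equation}

Suppose that $p\le2$ and that $u\neq0$ scatters. Then $v(t)\to v_+=\mathcal Wu_+\neq0$ in $L^2$, so $F(v(t))\to F(v_+)$ in $L^{2/p}$. Choose $\psi$ with $\langle F(v_+),\psi\rangle=1$. Since $t^{1-p}$ is not integrable at infinity, \eqref{test} makes $\langle v,\psi\rangle$ unbounded. This contradicts conservation of mass.

From now on $2<p<3$. By \cite[Proposition 2]{PV2}, which holds for all $p>1$, and Sobolev's embedding,
\[
\|u\|_{L^4(\R;L^8)}^4\le CM^{3/2}E^{1/2}.
\]
With $\beta=4(p-2)/3$ we have $t^{1-p}\|v\|_p^p=t^{-1}\|u\|_p^p\le t^{-1}\|u\|_2^{p-\beta}\|u\|_8^\beta$. The integral of this over $[T,\infty)$ is $O(T^{-\beta/4})$. By \eqref{test}, $\langle v(t),\psi\rangle$ converges, uniformly for $u_0$ in bounded subsets of $H^1_0$. Hence $v(t)$ has a weak limit $v_+$ in $L^2$, and $u_0\mapsto v_+$ is continuous from $H^1_0$ to weak $L^2$.

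It follows that $U(-t)u(t)$ converges to $u_+=\mathcal W^*v_+$ weakly in $L^2$, and so weakly in $H^1_0$. Give $H^1_0$ the norm $\|f\|_*^2=\|f\|_2^2+\frac12\|\nabla f\|_2^2$, and define
\[
\mathfrak d(u_0)=\E(u_0)-\|u_+\|_*^2=\E(u_0)-\int_{\R^2}\Big(1+\frac{|y|^2}8\Big)|v_+|^2\,dy .
\]
Since $\|U(-t)u(t)\|_*^2\le\E(u_0)$, we have $\mathfrak d\geq0$, and the convergence is strong in $H^1_0$ when $\mathfrak d(u_0)=0$. The last integral is weakly lower semicontinuous in $v_+$. So $\mathfrak d$ is upper semicontinuous, and $\{\mathfrak d=0\}=\bigcap_k\{\mathfrak d<1/k\}$ is a $G_\delta$ set. It remains to prove that $\mathfrak d(u_0)=0$ when $|x|u_0\in L^2$, as such data are dense.

For such data $xu\in C(\R;L^2)$ and $\frac d{dt}\|xu\|_2^2=4P_x(u)$. Lemma \ref{virial} and \eqref{trunc} with $Z=x$ give, in the sense of distributions,
\[
\frac d{dt}P_x(u)\geq2\|\nabla u\|_2^2+2\,\frac{p-1}{p+1}\|u\|_{p+1}^{p+1}.
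\]
Therefore the pseudo--conformal energy
\[
h(t)=\|(x+2it\nabla)u\|_2^2+\frac{8t^2}{p+1}\|u\|_{p+1}^{p+1}=\|xu\|_2^2-4tP_x(u)+8t^2E
\]
satisfies $h'\le\frac{8(3-p)t}{p+1}\|u\|_{p+1}^{p+1}\le(3-p)h/t$. Thus $h(t)\lesssim t^{3-p}$ for $t\geq1$, with constants now depending on $u$. In terms of $v$,
\begin{equation}\label{pc}
2\|\nabla v(t)\|_2=\|(x+2it\nabla)u\|_2\lesssim t^{(3-p)/2},\qquad\|v(t)\|_{p+1}\lesssim1 .
\end{equation}
For $1\le s\le\tau$ the function $v(s)$ belongs to $H^1_0(\tau^{-1}\Omega)$, so we may test \eqref{lens} against it. For $t\geq s$, conservation of mass and \eqref{pc} give
\begin{align*}
\|v(t)-v(s)\|_2^2&=-2\re\langle v(t)-v(s),v(s)\rangle\\
&\lesssim\int_s^t\big(\tau^{-2}(\tau s)^{(3-p)/2}+\tau^{1-p}\big)\,d\tau\lesssim s^{2-p}.
\end{align*}
So $v(t)\to v_+$ in $L^2$.

Let $b=\max(|y|-\rho,0)$. The local conservation of mass for \eqref{lens} gives $|\frac d{dt}\|bv\|_2^2|\le4t^{-2}\|bv\|_2\|\nabla v\|_2$. Hence $\|bv(t)\|_2\le\|bv(s)\|_2+Cs^{(1-p)/2}$ for $t\geq s$. As $|y|=\min(|y|,\rho)+b$,
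\[
\limsup_{t\to\infty}\|yv(t)\|_2\le\|yv_+\|_2+\|bv(s)\|_2+Cs^{(1-p)/2}.
\]
Letting $\rho\to\infty$ and then $s\to\infty$ removes the last two terms. By \eqref{pc}, $\|\nabla u(t)\|_2=\frac12\|yv(t)\|_2+o(1)$ and $\|u(t)\|_{p+1}\to0$. So $E\le\frac18\|yv_+\|_2^2$. Since $M=\|v_+\|_2^2$, we conclude that $\mathfrak d(u_0)=0$.
\end{proof}

\begin{remark}
One expects Theorem \ref{main} to hold outside every non--trapping obstacle, and we have not proved this. For all such obstacles and all $p\geq3$, Propositions \ref{cauchy} and \ref{decouple} give scattering for small data, and for any solution whose mass in $K$ tends to zero as $|t|\to\infty$. By Theorem \ref{general}, the only thing missing is to exclude precompact orbits. The fields used in the linear theory \cite{MRS} do not do this, because they leave the sign of $\Delta\dv Z$ uncontrolled. We also do not know whether Theorem \ref{low} holds for all data when $2<p<3$, a question which is open even without an obstacle.
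\end{remark}

\end{document}
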